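\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{cor}{Corollary}
\def\mn{\medskip\noindent}
\def\ep{\epsilon}
\def\ZZ{\mathbb{Z}}

\begin{document}

\title{Two stationary distributions for the threshold contact process and the noisy majority vote on $\ZZ^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two-phase coexistence for threshold dynamics that have all the symmetries of the lattice. Our first model is the discrete time threshold contact process on $\ZZ^d$, $d\ge2$, in which the neighborhood is a large box and the threshold is half its size. For an interval of parameter values the process survives while the empty state is stable under spontaneous births. Our second model is the nearest neighbor noisy majority vote on $\ZZ^2$. If the noise is small and favors 0 by any fixed ratio, however close to one, then a suitable small bias toward 1 in breaking ties produces two stationary distributions. In both models coexistence holds on an open set of parameters with strictly positive rates, although neither noiseless rule erodes finite islands of both phases. The erosion is created by the noise, which makes the direction in which a flat interface moves depend on its orientation.
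\end{abstract}

\section{Introduction}

In the threshold-$\theta$ contact process a site can become occupied only if at least $\theta$ of its neighbors are occupied. When $\theta\ge2$, mean field theory predicts a first order phase transition, in which a dense phase and the empty state are stable at the same time. Fontes and Schonmann (2008) proved that the transition is discontinuous on trees of large degree. Chatterjee and Durrett (2013) confirmed the picture in discrete time on random $r$-regular graphs and $r$-trees with $r\ge\theta+2$, and Nam (2019) treated general degree distributions. These proofs need a tree or an expander. Chatterjee and Durrett singled out three questions, and noted that the nature of the transition on $\ZZ^d$ was unknown.

\mn
Q1. Does the process die out from a product measure of small density?

\mn
Q2. Does the density of the upper invariant measure jump at the critical value?

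\mn
Q3. Is 0 stable? That is, if we add spontaneous births with probability $\beta$ and start from all 0's, does the limiting density tend to 0 with $\beta$?

\medskip
This paper is about Q3. A positive answer at a parameter value where the process survives gives a system with positive rates and two stationary distributions, one dense and one sparse.

On $\ZZ^d$ the known positive answers use neighborhoods with a preferred direction. Toom (1980) proved that the majority vote of $x$, $x+e_1$ and $x+e_2$ has two stationary distributions under any small noise. Durrett and Gray (1985) showed that 0 is stable when a birth at $x$ needs parents at $x+e_1$ and $x+e_2$. Chen (1994) extended this to the model in which three of the four corner pairs can give birth. When all four can, Chen (1992) found that 0 is unstable for large birth rates.

The same obstacle appears for the majority vote with a symmetric neighborhood. It is a long-standing conjecture that on $\ZZ^2$ this process has two stationary distributions when the noise is small and unbiased. See Example I.4.3(e) in Liggett (1985), the simulations of de Oliveira (1992), and the discussion in Swart, Szab\'o and Toninelli (2022). Coexistence has been proved on trees, by Bramson and Gray (2021) and Ding and Huang (2025).

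The general tool for such problems is Toom's theorem. It says that a phase of a deterministic monotone rule is stable under noise if and only if the rule erodes finite islands of the other phase. Bramson and Gray (1991) gave a renormalization proof, and Swart, Szab\'o and Toninelli (2022, 2025) extended the contour method to some random rules. A threshold rule with a symmetric neighborhood cannot erode both kinds of islands. If the threshold is at most half the neighborhood then an occupied half-space never retreats, and otherwise a vacant one never does. One might therefore expect these systems to behave like the Ising model, where coexistence requires a parameter to be tuned exactly.

We will show that they can coexist on an open set of parameters. In the presence of noise, the 1's can advance across interfaces of one orientation while the 0's advance across interfaces of another. Each kind of island is then squeezed between two parallel fronts. This explanation of robust coexistence goes back to Bennett and Grinstein (1985), and Liu, Guo and Evans (2007) observed it in simulations of the symmetric quadratic contact process. To our knowledge, no published proof gives two stationary distributions for a noisy threshold or majority rule with a symmetric neighborhood on $\ZZ^d$.

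\subsection{Defining the processes}

We identify a configuration with its set of occupied sites. Throughout, $|x|$ is the sup norm and $\Lambda(x,n)=\{y:|y-x|\le n\}$.

For the {\it threshold contact process} let
$$
{\cal N}=\Lambda(0,R)\setminus\{0\},\qquad \theta=|{\cal N}|/2 .
$$
A site $x$ is {\it eligible} at time $t+1$ if $|\xi_t\cap(x+{\cal N})|\ge\theta$. At each time, each site is independently {\it killed} with probability $1-p$ and has a spontaneous birth with probability $\beta$. A site is occupied if it is eligible and not killed, or if it has a spontaneous birth. Thus the process is a noisy majority vote in which ties go to 1.

The {\it majority vote process} on $\ZZ^2$ runs in continuous time. Each site has four independent Poisson processes of marks.
\begin{center}
\begin{tabular}{lll}
mark & rate & new state of the site\\ \hline
majority & 1 & majority of the four neighbors, ties decided by a fair coin\\
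tie & $h$ & majority of the four neighbors, ties decided for 1\\
death & $q$ & 0\\
birth & $\beta$ & 1
\end{tabular}
\end{center}
A tie mark applies the nearest neighbor threshold-2 rule. When $h=0$ and $\beta=q$ this is the model of de Oliveira (1992).

Both processes are attractive. Starting from all 1's and from all 0's, they converge to translation invariant stationary distributions, whose densities we call $\rho^+$ and $\rho^-$.

\subsection{Main results}

\subsubsection{Survival and stability of 0}

Write $p=1-\mu/\theta$, so that $\mu$ is the mean number of killed sites in half a neighborhood.

\begin{theorem}\label{box}
Let $d\ge2$ and $\ep>0$. If $R\ge R_0(d,\ep)$, then the threshold contact process has the following properties.

(a) If $\mu\le0.56$ then $\rho^+\ge1-\ep$ for all $\beta\ge0$.

(b) If $\mu\ge0.55$ then $\lim_{\beta\to0}\rho^-=0$.
\end{theorem}

\noindent
The two ranges overlap, so monotonicity gives

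\begin{cor}
If $d\ge 2$ and $R$ is large, there is a $\beta_0>0$ so that the process has at least two stationary distributions whenever $0.55\le\mu\le0.56$ and $\beta\le\beta_0$.
\end{cor}

\subsubsection{The nearest neighbor majority vote}

In Theorem \ref{box} the range is large and the noise is almost one-sided. Our next result needs neither assumption.

\begin{theorem}\label{maj}
There is an absolute constant $C_0$ so that the following holds for every $\delta>0$. In the majority vote process on $\ZZ^2$ we have $\rho^+\to1$ and $\rho^-\to0$ as $q\to0$, uniformly over
$$
0\le\beta\le(1-\delta)q,\qquad C_0(q-\beta)\le h\le q/\delta .
$$
In particular, there are at least two stationary distributions when $q\le q_0(\delta)$.
\end{theorem}

Taking $\beta=(1-\delta)q$ and $h=C_0\delta q$, we see that at low noise the symmetric majority vote has two stationary distributions after its flip rates are changed by an arbitrarily small relative amount. Our results do not cover the exactly symmetric point $\beta=q$, $h=0$, where no interface has a drift, and they do not settle Q2.

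\subsection{Moving interfaces}

The proofs rest on the following criterion. It says that a phase is stable if it advances in two opposite directions, with an error probability that is polynomially small in the size of the blocks. It is a quantitative form of a special case of Toom's theorem. We need the polynomial bound because our interfaces move very slowly.

\begin{proposition}\label{crit}
There is an integer $\alpha=\alpha(d)$ with the following property. Let $r\ge2$ be an integer, let $\ell$ be a linear function with $|\ell(y)|\le r|y|$, and for $\sigma=\pm1$ put
$$
S_\sigma=\{y\in\Lambda(0,r):\sigma\ell(y)\ge1\}.
$$
Let $X_j\subset\ZZ^d$ be random sets with $X_0=\ZZ^d$, and let $B\subset\ZZ^d\times\{1,2,\ldots\}$ be a random set of bad points. Suppose that

(i) each point is bad with probability at most $\ep\le r^{-\alpha}$, and the restrictions of $B$ to any two sets at distance more than $r$ are independent;

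(ii) if $(x,j)\notin B$ and $x+S_\sigma\subset X_{j-1}$ for some $\sigma$, then $x\in X_j$.

\noindent
Then $P(x\notin X_j)\le r^\alpha\ep$ for all $x$ and $j$.
\end{proposition}

For Theorem \ref{box} we will find two orientations for which the interface reduces to a one dimensional system. For Theorem \ref{maj} we compute the speed of an interface to first order in the noise. To treat both phases at once, we allow the tie marks to decide ties for 1, indicated by $\kappa=1$, or for 0, indicated by $\kappa=-1$. The number $s$ below describes the slope of the interface.

\begin{proposition}\label{speed}
For each $s\in(0,1/2]$ there is a constant $a_s\ge1$ so that the following holds for every $\delta>0$. Consider the majority vote process with death rate $q_-$, birth rate $q_+$, and tie marks of type $\kappa$ at rate $h$. As $q\to0$ we have $\rho^+\to1$, uniformly over rates that satisfy $q_-,q_+,h\le q/\delta$ and
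\begin{equation}\label{cond}
\kappa s(1-s)h-a(q_--q_+)\ge\delta q\qquad\hbox{for all }a\in[1/2,a_s].
\end{equation}
\end{proposition}

Ties occur only at the corners of an interface, which have density proportional to $s(1-s)$, while the noise acts all along it. So the tie bias wins on the diagonal and the noise bias wins near the axes.

\begin{proof}[Proof of Theorem \ref{maj}]
We may assume $\delta\le1$. Let $C_0=4a_{1/2}+4$. With $s=1/2$, $\kappa=1$, $q_-=q$ and $q_+=\beta$, the left side of \eqref{cond} is at least $q-\beta\ge\delta q$, so $\rho^+\to1$. Exchanging 0's and 1's gives the process with $\kappa=-1$, $q_-=\beta$ and $q_+=q$. For $s=\delta^2/4$ the left side of \eqref{cond} is then at least $-sq/\delta+\delta q/2=\delta q/4$. Proposition \ref{speed}, with $\delta/4$ in place of $\delta$, gives $\rho^-\to0$.
\end{proof}

Theorem \ref{box} is proved in Sections \ref{survsec} and \ref{stabsec}, Proposition \ref{speed} in Sections \ref{stairsec} and \ref{speedsec}, and Proposition \ref{crit} in Section \ref{critsec}.

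\section{Survival of the threshold contact process}\label{survsec}

When $\beta=0$ the sets $A_t$ of eligible sites obey a monotone recursion, which we can start from any $A_0$. Namely, $x\in A_{t+1}$ if and only if at least $\theta$ neighbors of $x$ lie in $A_t$ and are not killed at time $t$.

\begin{proof}[Proof of Theorem \ref{box}(a)]
By monotonicity we can take $\beta=0$ and $\mu=0.56$. Let $T=R^2$, $m=\lceil\sqrt R\,\rceil$, $M=R^4$, and
$$
\ell(x)=x_1+Mx_2+\cdots+M^{d-1}x_d .
$$
Write sites as $(i,z)$ with $z\in\ZZ^{d-1}$. We start from
$$
A_0=\{\ell\le-1\}=\{(i,z):i\le a_0(z)\},\qquad a_0(z)=-1-\ell(0,z).
$$
The endpoints $a_0(z)$ of distinct lines within distance $R$ of each other differ by at least $M$, so each endpoint will move on its own.

Let $W(a,z)$ be the set of sites $(i,z')$ with
$$
a-m-R\le i\le a+1+R,\qquad |z'-z|\le R,\qquad \ell(0,z'-z)\le0 .
$$
It has $(1+o(1))\theta$ elements as $R\to\infty$. Let $V_t(z)$ be the number of sites of $W(a_t(z),z)$ killed at time $t$, and put
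$$
a_{t+1}(z)=\begin{cases}a_t(z)+1&\hbox{if }V_t(z)=0,\\ a_t(z)-\min(V_t(z),m)&\hbox{otherwise.}\end{cases}
$$
For fixed $z$ this is a random walk with steps in $[-m,1]$. As $R\to\infty$ its mean step tends to $e^{-\mu}-\mu>0.01$. By Hoeffding's inequality, $P(a_T(0)<0)\le e^{-cR}$.

Suppose that no neighborhood centered in $\Lambda(0,RT)$ contains more than $m$ killed sites at any time $t<T$. This fails with probability at most $T(2RT+1)^d(2\mu)^m/m!$. We claim that $A_t$ then contains all $(i,z)\in\Lambda(0,R(T-t))$ with $i\le a_t(z)$.

For the induction step take $x=(i,z)\in\Lambda(0,R(T-t-1))$ with $i\le a_{t+1}(z)$, and let $a=a_t(z)$. If $|z'-z|\le R$ and $\ell(0,z'-z)<0$, then
$$
a_t(z')\ge a+M-2mT\ge i+R .
$$
These lines supply $\theta-R$ neighbors of $x$ in $A_t$. The line of $x$ supplies $R$ more on the left and $\min(R,(a-i)^+)$ on the right, for a total of $\theta+\min(R,(a-i)^+)$. If $a-i\ge m$, at most $m$ of them are killed. If $a-i<m$, they all lie in $W(a,z)$, and $i\le a_{t+1}(z)$ implies $V_t(z)\le(a-i)^+$. In both cases $x\in A_{t+1}$, which proves the claim.

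Hence $P(0\notin A_T)$ tends to 0 faster than any power of $R$. By symmetry the same is true starting from $\{\ell\ge1\}$. Call $(x,j)$ bad if, for some $\sigma$, the recursion started at time $(j-1)T$ from $\{y:\sigma\ell(y-x)\ge1\}$ does not contain $x$ at time $jT$. The outcome at $x$ depends only on initial states and killed sites in $\Lambda(x,RT)$. So Proposition \ref{crit} applies with $r=R^{4d}$ to $X_j=A_{jT}$, where now $A_0=\ZZ^d$. It gives $\rho^+\ge p(1-o(1))$, which tends to 1.
\end{proof}

\section{Stability of 0}\label{stabsec}

We now choose a hyperplane through the origin that contains only two points of ${\cal N}$.

\begin{proof}[Proof of Theorem \ref{box}(b)]
By monotonicity we can take $\mu=0.55$. Let $v=(v_1,1,0,\ldots,0)$ with $v_1=\lfloor R/2\rfloor+1$, let $M=R^4$, and put
$$
\ell(x)=x_1-v_1x_2+\sum_{i=3}^dM^{i-2}x_i .
$$
The only zeros of $\ell$ in ${\cal N}$ are $\pm v$, so ${\cal N}^-=\{y\in{\cal N}:\ell(y)<0\}$ has $\theta-1$ elements.

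First let $\beta=0$ and $A_0=\{\ell\le0\}$. A site outside this half-space has at most $\theta-1$ neighbors in it, so $A_t\subset A_0$ for all $t$. Let $V_t(i)$ be the number of sites of $iv+{\cal N}^-$ killed at time $t$. The indicator of $\{iv\in A_t\}$ is at most $\chi_t(i)$, where $\chi_0\equiv1$ and
$$
\chi_{t+1}(i)=1\quad\hbox{if and only if}\quad\chi_t(i-1)+\chi_t(i+1)\ge1+V_t(i).
$$
We will show that for large $R$, with constants that depend on $R$,
\begin{equation}\label{decay}
P(\chi_T(0)=1)\le Ce^{-c\sqrt T}.
\end{equation}

Only points with $i+t\equiv T$ mod 2 matter. Call $[a,b]$ a gap at time $t$ if $\chi_t$ vanishes at $a,a+2,\ldots,b$. In that case $\chi_{t+1}$ vanishes at $a+1,\ldots,b-1$. It also vanishes at $a-1$ if $V=V_t(a-1)\ge1$, and at $a-3$ if $V'=V_t(a-3)\ge2$. So we can move the left end of the gap outward by
$$
Y=-1+2\cdot1_{\{V\ge1\}}+2\cdot1_{\{V\ge1,\,V'\ge2\}},
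$$
and similarly for the right end.

The box $\Lambda(0,R)\cap\Lambda(2v,R)$ has $(1+o(1))\theta$ points. It is preserved by $y\mapsto2v-y$, which changes the sign of $\ell$. Hence ${\cal N}^-\cap({\cal N}^-+2v)$ has $(1/2+o(1))\theta$ points. As $R\to\infty$, therefore, $(V,V')$ converges in distribution to $(U_0+U_1,U_0+U_2)$, where the $U_i$ are independent Poisson with mean $\mu/2$. It follows that
$$
EY\to3-(6+2\mu)e^{-\mu}+(2+\mu)e^{-3\mu/2}=0.021\ldots>0 .
$$
Fix $R$ large enough that $EY>0$.

Until the gap closes, each end performs a random walk with bounded steps and outward drift. So, with probability at least $1-Ce^{-cn}$, a gap of length $n$ never closes, and for all $t$ each of its ends moves outward by at least $ct-n/4$ in $t$ steps. A gap of any fixed length is created in one step with positive probability. Hence, with probability bounded away from 0, the killed sites within distance $Cn$ of a given point create a gap of length $cn$ at time $n$. Using $n$ disjoint regions, we find such a gap within distance $Cn^2$ of the origin with probability at least $1-e^{-cn}$. With probability at least $1-Ce^{-cn}$, this gap covers the origin from time $C'n^2$ on. This proves \eqref{decay}.

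Now let $\beta>0$, start from all 0's, and let $X_j$ be the set of vacant sites at time $jT$. Call $(x,j)$ bad if there is a spontaneous birth in $\Lambda(x,RT)$ during $((j-1)T,jT]$. Also call it bad if, for some $\sigma$, the process without spontaneous births started at time $(j-1)T$ from $\{y:\sigma\ell(y-x)\le0\}$ occupies $x$ at time $jT$. Since $\ell$ is integer valued, (ii) of Proposition \ref{crit} holds with $r=2RT$. For large $T$ and small $\beta$, so does (i), with
$$
\ep=Ce^{-c\sqrt T}+\beta T(2RT+1)^d .
$$
Thus $\limsup_{\beta\to0}\rho^-\le C(2RT)^\alpha e^{-c\sqrt T}$. Letting $T\to\infty$ completes the proof.
\end{proof}

\section{Estimates for staircases}\label{stairsec}

This section concerns the {\it pure dynamics} on $\ZZ^2$, which uses only the majority marks. Constants may depend on $s$.

A {\it staircase} is a nonempty proper subset $\zeta$ of $\ZZ^2$ such that $x\in\zeta$ and $y\le x$ coordinatewise imply $y\in\zeta$. Its height function
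$$
H(u)=\max\{x_1+x_2:x\in\zeta,\ x_1-x_2=u\}
$$
has increments $\pm1$. The {\it core} of a configuration $\xi$ is the set of $z$ such that every $y\le z$ is in $\xi$. It is the largest staircase contained in $\xi$.

The pure dynamics preserves staircases. Each local maximum of $H$ drops by 2, and each local minimum rises by 2, at rate $1/2$. So the increments perform the symmetric exclusion process, a correspondence that goes back to Rost (1981); see also Lacoin, Simenhaus and Toninelli (2014). The drift of $H$ is half its discrete Laplacian, and we write $P_t$ for the corresponding heat semigroup. Let $\pi_s$ be the law of the staircase with $H(0)=0$ whose increments are independent and equal to $+1$ with probability $s$. This law of the increments is stationary.

\begin{lemma}\label{mild}
Suppose that $H$ follows the pure dynamics, except for bounded adapted jumps $E_k$ at finitely many deterministic times $t_k$. Then
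$$
H_t=P_tH_0+M_t+\sum_{t_k\le t}P_{t-t_k}E_k ,
$$
where for $t,n,\lambda\ge1$ each of the bounds
$$
|M_t(u)|\le\lambda^2t^{1/4},\qquad|M_t(u+n)-M_t(u)|\le\lambda^2\sqrt n
$$
fails with probability at most $2e^{-c\lambda^2}$.
\end{lemma}

\begin{proof}
This is Duhamel's formula, in which $M_t(u)$ is the integral of the heat kernel against the compensated corner flips. The two quantities are terminal values of martingales with bounded jumps. Their predictable variations are at most
$$
C\int_0^tP_{2t'}(0)\,dt'\le C\sqrt t\qquad\hbox{and}\qquad C\int_0^\infty\bigl(P_{2t'}(0)-P_{2t'}(n)\bigr)dt'\le Cn .
$$
Now use the Bernstein inequality for martingales.
\end{proof}

\begin{lemma}\label{mix}
Starting from any staircase, the law of $n$ consecutive increments at time $t$ is within $Cn^2/\sqrt t$, in total variation, of its average over all permutations.
\end{lemma}

\begin{proof}
Construct the exclusion process by letting each edge ring at rate 1, with a fair coin deciding whether to exchange the two values. Trace two adjacent values backward from time $t$. Until an edge between them rings, their distance is a simple random walk reflected at 1. So the probability that no such ring occurs is at most $C/\sqrt t$. Reversing the coin at the first such ring transposes the two values at time $t$ and changes nothing else. Hence an adjacent transposition moves the law by at most $C/\sqrt t$. Every permutation is a product of at most $n^2$ of them.
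\end{proof}

The next lemma describes the effect of one noise event. Let $\zeta_0$ have law $\pi_s$, so that $(j,j)\in\zeta_0$ if and only if $j\le0$. Let $\xi^j_0$ be $\zeta_0$ with the state of $(j,j)$ reversed. Run both configurations with the same majority marks, and put
$$
N_j(t)=|\xi^j_t\,\triangle\,\zeta_t|,\qquad G_j(t)=|\xi^j_t\setminus\hbox{core}(\xi^j_t)| .
$$

\begin{lemma}\label{flip}
(i) $EN_j(t)=EN_{1-j}(t)$.

(ii) $EN_0(t)\ge3/4$.

(iii) $EN_j(t)+EG_j(t)\le Ce^{-c|j|}+C(1+j^2)e^{-ct}$.

(iv) For each $j$, $\tau^{-1}\int_0^\tau EG_j(t)\,dt\to0$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
We begin with two observations. Let $x=(j,j)$, and define staircases
$$
\zeta^-_0=\zeta_0\setminus\{y:y\ge x\},\qquad\zeta_0^+=\zeta_0\cup\{y:y\le x\}.
$$
One of them equals $\zeta_0$. By monotonicity $\zeta_t^-\subset\xi^j_t\subset\zeta_t^+$, so $N_j(t)$ and $G_j(t)$ are at most $Z_t=|\zeta_t^+\setminus\zeta^-_t|$. The drift of $Z_t$ is a telescoping sum, and $Z_t$ jumps by $\pm1$ at rate at most $5Z_t$. So it is a martingale, and
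\begin{equation}\label{Z2}
EZ_t^2\le C(1+j^4)(1+t).
\end{equation}
A maximal element of $\zeta_t^+\setminus\zeta_t^-$ is a corner of $\zeta^+_t$ and is removed at rate $1/2$. Thus $Z_t$ is a simple random walk, run at rate at least 1 until it hits 0, and
\begin{equation}\label{Zhit}
P(Z_t>0)\le C(1+j^2)/\sqrt t .
\end{equation}

Second, call $(y,y+e_i)$ an {\it inversion} if $y$ is vacant and $y+e_i$ is occupied. A row or column with $k$ inversions contains $2k+1$ disagreeing neighbor pairs. A majority mark never increases the number of such pairs, so it never increases the number of inversions. Hence $\xi^j_t$ has at most two.

\mn
(i) Replace $\zeta$ by $\{(1,1)-y:y\notin\zeta\}$. This map reverses the order of the increments, so it preserves $\pi_s$. It also preserves the law of the pure dynamics, and it exchanges the roles of $j$ and $1-j$.

\mn
(ii) With probability $1-s(1-s)\ge3/4$, at least one of $e_1,e_2$ is vacant in $\zeta_0$. Suppose $e_2$ is; in the other case use rows instead of columns. Then $\xi^0_0$ has the form $\{y:y_2\le g(y_1)\}$ and has at most one inversion. In such a configuration $g(i+1)\le g(i)+1$, so only $(i,g(i))$ and $(i,g(i)+1)$ can flip, and the form is preserved. Each neighboring column that is lower makes $g(i)$ decrease at rate $1/2$, and each one that is higher makes it increase at rate $1/2$. So the drift of $g(i)$ is $J_i-J_{i-1}$, where $J_i=\frac12\,\hbox{sign}(g(i+1)-g(i))$. The same formula holds for $\zeta_t\supset\xi^0_t$. Subtracting and summing over $i$, we see that $N_0(t)$ is a martingale with mean 1 for each such $\zeta_0$.

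\mn
(iii) Let $U$ be the time of the first mark at $x$, and let $U'$ be the first time that $\zeta_t$ is not constant on $\Lambda(x,2)$. If $U<U'$ then $\xi^j_t=\zeta_t$ for $t\ge U$. So each of the two expectations is at most
$$
E(Z_t;U>t)+E(Z_t;U'\le U\le t)\le E(Z_t;U>t)+\sum_{n\ge0}E(Z_{n+1};\,n\le U'<n+1,\ U\ge U'),
$$
by optional stopping. The event in the $n$th term has probability at most $e^{-n}$. Since information travels at finite speed, it also has probability at most $Ce^{-c|j|}$ when $n\le c|j|$. Now use \eqref{Z2} and the Cauchy--Schwarz inequality.

\mn
(iv) Call a vacant site {\it lone} if its four neighbors are occupied. A lone vacancy accounts for both inversions. It is filled at rate 1, and after that there are no inversions. By optional stopping at the time it is filled,
\begin{equation}\label{lone}
\int_0^\infty E(Z_t;\ \xi^j_t\hbox{ has a lone vacancy})\,dt\le EZ_0+1 .
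\end{equation}

Let $z$ be occupied but not in the core, and suppose that its row and column contain no inversion. Then any vacant $y\le z$ is smaller than $z$ in both coordinates, and there is an inversion in the row of $y$ and another in its column. There are only two inversions, so $y$ is unique, and hence lone. When there is no lone vacancy, we conclude that $G_j(t)\le2K_t$, where $K_t$ is the largest number of sites of $\zeta_t^+\setminus\zeta_t^-$ in one row or column.

Outside an event whose probability decays faster than any power of $t$, two things are true. The set $\zeta_t^+\setminus\zeta_t^-$ lies in $\Lambda(0,t^2)$. Also, any $n\ge\log^2t$ consecutive increments of $\zeta_t$ in $[-10t^2,10t^2]$ include at least $sn/2$ of each sign. Take a longest segment $[y,z]$ of a row or column in $\zeta_t^+\setminus\zeta_t^-$. If $\zeta^+=\zeta$, the difference contains all sites of $\zeta_t$ that are $\ge y$. If $\zeta^-=\zeta$, it contains all sites outside $\zeta_t$ that are $\le z$. In both cases the condition on the increments gives $Z_t\ge cK_t^2$ when $K_t\ge C\log^2t$. Using \eqref{Z2} on the exceptional event,
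$$
EK_t\le C\sqrt{EZ_t\cdot P(Z_t>0)}+C(\log^2t)P(Z_t>0)+o(1).
$$
This tends to 0 by \eqref{Zhit}. Together with \eqref{lone}, it proves (iv).
\end{proof}

\section{Proof of Proposition \ref{speed}}\label{speedsec}

Call the birth, death and tie marks {\it rare}. We will run the process from a staircase for a period in which rare marks are sparse, replace the result by a staircase inside it, and repeat. Lemma \ref{flip}(iv) says that the replacement costs much less than the drift.

Let $\lambda=\lceil\log(1/q)\rceil$ and
$$
t_0=\lambda^3,\qquad w=\lambda^4,\qquad\tau=\lambda^{20},\qquad L=\lambda^{21},\qquad m=\lambda^{50}.
$$
All of these are $q^{-o(1)}$. {\it Period $k$} is the time interval $(k\tau,(k+1)\tau]$. Let $T$ be the multiple of $\tau$ nearest to $q^{-3/2}$, let $K=3\alpha+10$, and put
$$
\ell(x)=x_1+x_2-(2s-1)(x_1-x_2).
$$
Constants may depend on $s$ and $\delta$. We say that an event is {\it very likely} if it fails with probability $O(q^{3\alpha+1})$.

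\mn
{\it Step I: Reduction to one block.} An {\it influence path} is a nearest neighbor path $y_0,\ldots,y_n$ together with marks at $y_1,\ldots,y_n$ at increasing times. The state of a site is determined by the marks and initial states along the influence paths that end there. The expected number of paths with $n$ steps that end at a given site and take time at most $t$ is at most $(Ct)^n/n!$.

Let $V_k$ be the set of vacant sites at time $k\tau$ in the process started from all 1's at time $(k-1)\tau$. We will prove:

\mn
$(*)$ {\it If $\xi_0=\{\ell\le-1\}\setminus V_0$, then it is very likely that $0\in\xi_T\cup V_{T/\tau}$.}

\medskip
To see that this is enough, call $(0,1)$ bad if the conclusion of $(*)$ fails for $\ell$ or for $-\ell$, or if some influence path during $[-\tau,T]$ that ends at 0 leaves $\Lambda(0,T^2)$. This event depends only on the marks in a box of radius $T^2+1$. Define the other bad points by translation. Proposition \ref{crit} applies with $r=3T^2$ and $X_j=\xi_{jT}\cup V_{jT/\tau}$, where now $\xi_0=\ZZ^2$. Since $r^\alpha q^{3\alpha+1}\to0$ and $P(0\in V_k)\to0$, we get $\rho^+\to1$.

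In proving $(*)$ we may, and will, delete the rare marks outside $\Lambda(0,T^2)$.

\mn
{\it Step II: Vacancies in the bulk.} Say that a finite set is {\it swept} if its sites receive majority marks with coin 1 in order of increasing $x_1+x_2$, with no other marks on the set meanwhile. By union bounds, it is very likely that the following hold during $[-\tau,T]$.

\mn
(G1) An influence path that meets $\Lambda(0,2T^2)$ makes at most $w$ steps in time $t_0$, and at most $L$ steps in time $\tau$.

\mn
(G2) Every space-time box of side $4m^2$ contains at most $K$ rare marks.

\mn
(G3) Every set of at most $K^2$ sites in $\Lambda(0,2T^2)$ is swept in every time interval of length $\lambda^2$.

\medskip
Assume these, and consider a process started from all 1's. Join two death marks if their space-time distance is at most $3\lambda^2$. By (G2) each cluster has at most $K$ marks. Except at a death mark, a site needs two vacant neighbors to become vacant. So the vacancies produced by one cluster stay in the closure of its sites under this rule. Adding a site with two neighbors in a set does not increase the perimeter. Hence the closure has at most $K^2$ sites, each within $2K$ of a death mark, and a sweep refills all of them. It follows that different clusters do not interact, and that

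\mn
(B1) each vacancy at time $t$ is within $2K$ of a death mark that occurred in $[t-\lambda^2,t]$;

\mn
(B2) any two processes started from all 1's at times in $[-\tau,t-t_0]$ agree at time $t$.

\mn
{\it Step III: A staircase inside the process.} We define staircases $\zeta_k$, with height functions $H_k$, at the times $k\tau$. Start with $\zeta_{-1}=\{\ell\le-10L\}$. Let $n_1=\lceil q^{-1/1000}\rceil$, and call $H$ {\it regular} if
\begin{equation}\label{reg}
|H(u+n)-H(u)-(2s-1)n|\le n^{2/3}\qquad\hbox{for }n\in\{m,n_1\},\ |u|\le3T^2 .
\end{equation}
Let $\zeta'$ be the result of running the pure dynamics from $\zeta_k$ through period $k$. If $H_k$ is not regular, or if the marks of this period violate (G1) or (G2), put $\zeta_{k+1}=\zeta'$.

Otherwise, consider a rare mark of the period, at a site $x$. It is {\it relevant} if $\Lambda(x,2L)$ meets both $\zeta_k$ and its complement. It is {\it isolated} if no other rare mark of the period is within distance $m^2$. It is {\it late} if it occurs in the last $t_0$ units of the period, and {\it early} otherwise. Let $\xi^x$ be the result of running the period from $\zeta_k$ with this as the only rare mark, and let $Q(x,n)=\{y:y\ge x-(n,n)\}$. We obtain $\zeta_{k+1}$ from $\zeta'$ by making one change for each relevant mark.

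\mn
(a) If it is isolated and early, make the change that turns $\zeta'$ into the core of $\xi^x$.

\mn
(b) If it is isolated and late, remove $Q(x,w)$, unless $\Lambda(x,5w)\subset\zeta'$.

\mn
(c) If it is not isolated, remove $Q(x,iL)$. Here $i\ge 1$ is the smallest integer such that no rare mark of the period in $\Lambda(x,m^2)$ is within $3w$ of the boundary of this quadrant. By (G2), $i\le K+1$.

\medskip
By (G1), the core of $\xi^x$ lies between $\zeta'\setminus Q(x,L)$ and $\zeta'\cup\Lambda(x,L)$. The sides of a quadrant have slopes $\pm1$ in height coordinates, while \eqref{reg} keeps the slope of $H_k$ on scale $m$ away from $\pm1$. So each change affects only sites within $Cm$ of $x$, and alters heights by at most $CL$. Since the changes at isolated marks are far from all the others, $\zeta_{k+1}$ is a staircase. Let $E_k$ be $H_{k+1}$ minus the height function of $\zeta'$. In all cases,
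\begin{equation}\label{Ebd}
|E_k|\le CL,\quad\hbox{and $E_k(u)=0$ unless a relevant mark has $|x_1-x_2-u|\le Cm$.}
\end{equation}

\begin{lemma}\label{dom}
Suppose (G1)--(G3) hold and all the $H_k$ are regular. Then the process in $(*)$ satisfies $\xi_{k\tau}\supset\zeta_k\setminus V_k$ for $0\le k\le T/\tau$.
\end{lemma}

\begin{proof}
By (G1), sites outside $\Lambda(0,2T^2)$ are not influenced during one period by rare marks or by $V_k$, so we need only consider sites inside this box. We first show that for $k\ge-1$,
\begin{equation}\label{deep}
y\in V_{k+1}\cap\zeta_{k+1}\quad\hbox{implies}\quad\Lambda(y,2w)\subset\zeta_{k+1}.
\end{equation}
By (B1), $y$ is within $2K$ of a late death mark, at $x$ say. So $y$ was not added by rule (a), and $y\in\zeta'$. Suppose that $y'\in\Lambda(y,2w)$ is not in $\zeta_{k+1}$. If $y'\notin\zeta'$, then the death mark is relevant, and (b) or (c) removes $y$, a contradiction. Otherwise $y'$ was removed because of some relevant mark. If that mark is isolated, it is the death mark at $x$, and (b) removes $y$ as well. If it is not isolated, then $x$ is within $3w$ of the boundary of its quadrant, contrary to (c). This proves \eqref{deep}.

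The lemma holds for $k=0$, because $\zeta_0\subset\{\ell\le-1\}$. Assume it for $k$. Let $\hat\xi$ be the process started from $\zeta_k$ at time $k\tau$. We claim that at time $k\tau+t_0$ it agrees with the process started from $\zeta_k\setminus V_k$. The state of $y$ at that time depends only on the initial states in $\Lambda(y,w)$. If this box misses $V_k\cap\zeta_k$, these initial states are the same. If not, the box lies in $\zeta_k$ by \eqref{deep}, and the claim follows from (B2). By monotonicity, $\xi\supset\hat\xi$ at time $(k+1)\tau$.

It remains to show that each $y\in\zeta_{k+1}$ is in $\hat\xi_{(k+1)\tau}$ or in $V_{k+1}$. Suppose first that $\Lambda(y,L)$ contains no relevant mark. Then $y\in\zeta'$, so this box meets $\zeta_k$. If it lies in $\zeta_k$, then $\hat\xi$ agrees at $y$ with the process started from all 1's, as required. If not, any rare mark in it would be relevant, so there are none, and $\hat\xi$ agrees with $\zeta'$ at $y$.

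Now suppose that $\Lambda(y,L)$ contains a relevant mark, at $x$. Since $y$ was not removed by (c), the mark is isolated, and $\hat\xi$ agrees with $\xi^x$ at $y$. If the mark is early, then $y\in\hbox{core}(\xi^x)\subset\xi^x$. If it is late, then $y\in\zeta'$, and $\xi^x$ agrees with $\zeta'$ outside $\Lambda(x,w)$. In the remaining case $y\in\Lambda(x,w)$, and rule (b) shows that $\Lambda(x,5w)\subset\zeta'$. By (G1), the box $\Lambda(x,2w)$ was then fully occupied just before the mark. So $\xi^x$ again agrees at $y$ with the process started from all 1's.
\end{proof}

\noindent
{\it Step IV: It is very likely that all the $H_k$ are regular.} The function $H_{-1}$ is within 2 of $(2s-1)u-10L$. By Lemma \ref{mild}, it is very likely that the initial condition and the martingale contribute at most $4+\lambda^2\sqrt n$ to the left side of \eqref{reg}.

Given the past, the number of relevant marks in one period on one diagonal $x_1-x_2=u$ is Poisson with mean at most $Cq\tau L$. So it is very likely that every rectangle of pairs $(u,k)$, with $N$ elements say, contains at most $\lambda^2(1+q\tau LN)$ relevant marks.

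Consider the jumps $E_k$ whose age is in $[t,2t]$, where $t\ge\tau$; when $t=\tau$ include the younger ones too. Marks at horizontal distance more than $\lambda^2\sqrt t+Cm+n$ from $u$ have a negligible total effect. The number of the others is at most
$$
\lambda^2\bigl(1+q^{1-o(1)}t(\sqrt t+n)\bigr).
$$
By \eqref{Ebd} and the bound $C/t$ on the gradient of the heat kernel, each contributes at most $CL\min(1,mn/t)$. Summing over dyadic values of $t\le T$ gives at most
$$
CL\lambda^3+q^{1-o(1)}n\sqrt T=C\lambda^{24}+nq^{1/4-o(1)} .
$$
All of these terms are $o(n^{2/3})$ for $n=m$ and for $n=n_1$.

\mn
{\it Step V: The drift.} By Lemma \ref{dom}, it remains to show that $H_{T/\tau}(0)\ge0$ is very likely. Let $t_k=T-(k+1)\tau$ and $W_k=(P_{t_k}E_k)(0)$. By Lemma \ref{mild}, it is very likely that
\begin{equation}\label{final}
H_{T/\tau}(0)=\sum_kW_k+O(\lambda^2T^{1/4}).
\end{equation}
The error is $o(qT)$, because $qT\sim q^{-1/2}$ and $T^{1/4}\sim q^{-3/8}$.

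Let ${\cal F}_k$ be generated by the marks up to time $k\tau$. Given ${\cal F}_k$, the count of marks in Step IV shows that $|W_k|\le q^{-o(1)}(1+t_k)^{-1/2}$, except with probability $e^{-c\lambda^2}$. We always have $|W_k|\le CL$. By truncation and Azuma's inequality, it is very likely that replacing each $W_k$ by $E(W_k|{\cal F}_k)$ changes the sum by at most $q^{-o(1)}$.

The probability that two rare marks are involved in $E_k(u)$ is at most $q^{2-o(1)}$. So if $H_k$ is regular and $|u|\le T$, then
$$
E(E_k(u)|{\cal F}_k)=F_u(H_k)+O(q^{2-o(1)}),\qquad F_u(H)=\sum_{\rm types}\hbox{rate}\cdot\sum_x\int_0^\tau E\Delta^{x,t}(u)\,dt .
$$
Here the sum is over relevant sites $x$, and $\Delta^{x,t}$ is the change of height made by rule (a) or (b) when the only rare mark is at $(x,t)$. We set $\Delta^{x,t}(u)=0$ unless (G1) holds for paths that meet $\Lambda(x,m^2)$, and the inequality in \eqref{reg} with $n=m$ holds within $m^2$ of $u$. With this convention $F_u$ is defined for every $H$, satisfies $|F_u|\le q^{1-o(1)}$, and depends only on the increments within $2m^2$ of $u$. Let $\bar F$ be its mean under $\pi_s$. Values $|u|>T$ have negligible weight in $W_k$.

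Let $i=\lceil q^{-1/100}/\tau\rceil$, and condition on ${\cal F}_{k-i}$, with $H_{k-i}$ regular. Except with probability $q^{1/2}$, the next $i$ periods have no relevant mark within horizontal distance $(i\tau)^2$ of $u$, and $H_k$ agrees near $u$ with the pure evolution of $H_{k-i}$. For the pure evolution, consider the $n_1$ increments centered at $u$. By Lemma \ref{mild}, the fraction of them equal to $+1$ is very likely to be $s+O(n_1^{-1/3})$. By Lemma \ref{mix}, their law is within $Cq^{3/1000}$ of its average over permutations. Comparing sampling with and without replacement, we find that the law of the increments within $2m^2$ of $u$ is within $q^c$ of $\pi_s$. Hence
$$
E(F_u(H_k)|{\cal F}_{k-i})=\bar F+o(q).
$$
Apply Azuma's inequality to the variables $\sum_uP_{t_k}(u)F_u(H_k)$, separately for each residue class of $k$ mod $i$. It is very likely that the total deviation from the conditional means is at most $iq^{1-o(1)}\sqrt T=o(1)$. So \eqref{final} becomes
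\begin{equation}\label{final2}
H_{T/\tau}(0)=(T/\tau)\bar F+o(qT).
\end{equation}

Finally we compute $\bar F$. By translation invariance we can restrict $x$ to the diagonal $x_1=x_2$ and sum over $u$ instead. Under $\pi_s$ the events in our convention fail with probability smaller than any power of $q$, so by \eqref{Z2} we can ignore them. Each site gained or lost changes $\sum_uH(u)$ by 2.

A late mark has an effect for only $O(w)$ sites $x$ on the diagonal, and it removes $O(w^2)$ sites on average. So late marks contribute $O(qt_0w^3)=o(q\tau)$.

An early tie mark raises a local minimum if $\kappa=1$, lowers a local maximum if $\kappa=-1$, and otherwise does nothing. The result is a staircase, and the difference in area is a martingale afterward. These marks contribute $2\kappa s(1-s)h\tau+o(q\tau)$.

An early death at $(j,j)$, $j\le0$, with time $t\ge t_0$ remaining, changes $\sum_uH(u)$ by $-2N_j(t)-2G_j(t)$. An early birth with $j\ge1$ changes it by $2N_j(t)-2G_j(t)$. The relevant sites include all those with $|j|\le L$, and only sites with $|j|\le CL$. By Lemma \ref{flip}(iii) we can restrict to $-L<j\le L$. By (iii) and (iv), the terms $G_j$ contribute $o(q\tau)$. Using (i), we arrive at
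$$
\bar F=2\tau\bigl[\kappa s(1-s)h-a(q_--q_+)\bigr]+o(q\tau),\qquad a=\frac1\tau\int_{t_0}^\tau\sum_{-L<j\le0}EN_j(t)\,dt .
$$
By (ii) and (iii), for small $q$ we have $1/2\le a\le a_s$, where $a_s$ depends only on $s$. Now \eqref{cond} and \eqref{final2} give $H_{T/\tau}(0)\ge\delta qT>0$. This proves $(*)$ and Proposition \ref{speed}. \qed

\section{Proof of Proposition \ref{crit}}\label{critsec}

We sort the bad points into isolated clusters of increasing size, as in G\'acs and Reif (1988) and Durand, Romashchenko and Shen (2012). Let
$$
b_0=4r,\qquad a_k=10r^2b_k,\qquad c_k=2^{k+8}r^5b_k,\qquad b_{k+1}=4c_k .
$$
Put $B_0=B$ and
$$
B_{k+1}=\{z\in B_k: b_k<|z-z'|\le c_k\hbox{ for some }z'\in B_k\}.
$$
The event $\{z\in B_k\}$ depends only on $B$ within distance $b_k/3$ of $z$. So $\ep_k=\sup_zP(z\in B_k)$ satisfies $\ep_{k+1}\le(3c_k)^{d+1}\ep_k^2$. Since $\log c_k\le C(k+1)^2\log r$, we get $\ep_k\le(r^C\ep)^{2^k}$. If $\alpha(d)$ is large enough, it follows that
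\begin{equation}\label{sum}
\sum_{k\ge0}(3c_k)^{d+1}\ep_k\le r^\alpha\ep .
\end{equation}

Consider the following game. A token is at $(x,j)$. The player chooses a sign $\sigma$, and an opponent moves the token to any $(y,j-1)$ with $y\in x+S_\sigma$. Call a point {\it $k$-safe} if, starting there, the player can keep the token off $B\setminus B_k$ until time 0. By (ii), if the player can keep it off $B$ starting from $(x,j)$, then $x\in X_j$. We prove the following by induction, with $v_k=1/2+2^{-k-1}$.

\mn
(H$_k$) {\it From a $k$-safe point, and for either sign $\sigma$, the player can keep the token on $k$-safe points in such a way that, for every $n$, the first $n$ moves increase $\sigma\ell$ by at least $v_kn-b_k$.}

\medskip
For $k=0$ all points are safe, and the player always chooses $\sigma$. Assume (H$_k$). The set $B_k\setminus B_{k+1}$ splits into clusters of diameter at most $b_k$, at mutual distances more than $c_k$. If $(x_0,j_0)$ is an earliest point of a cluster, define its {\it shadow} to be
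$$
\{(x,j):0\le j-j_0\le a_k,\ |x-x_0|\le b_k+r(j-j_0)\}.
$$
The shadow contains the cluster. We claim that
\begin{equation}\label{shadow}
\hbox{a $k$-safe point outside all the shadows is $(k+1)$-safe.}
\end{equation}

We use induction on the time coordinate of the point $(x,j)$. If no move from $(x,j)$ can enter a shadow, any choice that keeps the token $k$-safe will do. Otherwise $(x,j)$ is just above the top of a shadow, so $j=j_0+a_k+1$. Choose $\sigma$ with $\sigma\ell(x-x_0)\ge0$, and use (H$_k$) until time $j_0+b_k$. The token is then at a site $y$ with
$$
\sigma\ell(y-x_0)\ge(a_k-b_k)/2-b_k>2r^2b_k ,
$$
so it is outside this shadow. At later times it cannot have met the cluster, and all other shadows are too far away to be reached. Its final position is $(k+1)$-safe by induction, and \eqref{shadow} follows.

To prove (H$_{k+1}$), start from a $(k+1)$-safe point. Use the strategy in (H$_k$) as long as the token is at distance more than $r$ from every shadow. By \eqref{shadow} it remains $(k+1)$-safe. When it is within $r$ of a shadow, play for $2a_k$ moves only to keep it $(k+1)$-safe, and then restart the strategy in (H$_k$). After such an interruption the token has left that shadow behind for good. So the starting times of two interruptions differ by at least $c_k/2r$. Each interruption, with its restart, costs at most $2a_k(r^2+1)+b_k\le30r^4b_k$. The gain in $n$ moves is therefore at least
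$$
v_kn-b_k-30r^4b_k(1+2rn/c_k)\ge v_{k+1}n-b_{k+1},
$$
which proves (H$_{k+1}$).

Finally, suppose that $x\notin X_j$. Only finitely many points can be reached from $(x,j)$, and almost surely none of them is in $B_k$ when $k$ is large. So for some $k$ the point $(x,j)$ is $k$-safe but not $(k+1)$-safe. By \eqref{shadow} it lies in a shadow, and hence within distance $c_k$ of $B_k$. The result now follows from \eqref{sum}. \qed

\section*{References}

\frenchspacing

\mn
Bennett, C.H., and Grinstein, G. (1985) Role of irreversibility in stabilizing complex and nonergodic behavior in locally interacting discrete systems. {\it Phys. Rev. Lett.} 55, 657--660

\mn
Bramson, M., and Gray, L. (1991) A useful renormalization argument. Pages 113--152 in {\it Random Walks, Brownian Motion, and Interacting Particle Systems.} Birkh\"auser, Boston

\mn
Bramson, M., and Gray, L. (2021) The majority vote process and other consensus processes on trees. {\it Ann. Appl. Probab.} 31, 169--198

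\mn
Chatterjee, S., and Durrett, R. (2013) A first order phase transition in the threshold $\theta\ge2$ contact process on random $r$-regular graphs and $r$-trees. {\it Stoch. Proc. Appl.} 123, 561--578

\mn
Chen, H.N. (1992) On the stability of a population growth model with sexual reproduction on $\ZZ^2$. {\it Ann. Probab.} 20, 232--285

\mn
Chen, H.N. (1994) On the stability of a population growth model with sexual reproduction on $\ZZ^d$, $d\ge2$. {\it Ann. Probab.} 22, 1195--1226

\mn
de Oliveira, M.J. (1992) Isotropic majority-vote model on a square lattice. {\it J. Stat. Phys.} 66, 273--281

\mn
Ding, J., and Huang, F. (2025) Non-ergodicity for the noisy majority vote process on trees. Preprint

\mn
Durand, B., Romashchenko, A., and Shen, A. (2012) Fixed-point tile sets and their applications. {\it J. Comput. System Sci.} 78, 731--764

\mn
Durrett, R., and Gray, L. (1985) Some peculiar properties of a particle system with sexual reproduction. Unpublished manuscript

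\mn
Fontes, L.R.G., and Schonmann, R.H. (2008) Threshold $\theta\ge2$ contact processes on homogeneous trees. {\it Probab. Theory Related Fields} 141, 513--541

\mn
G\'acs, P., and Reif, J. (1988) A simple three-dimensional real-time reliable cellular array. {\it J. Comput. System Sci.} 36, 125--147

\mn
Lacoin, H., Simenhaus, F., and Toninelli, F.L. (2014) Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow. {\it J. Eur. Math. Soc.} 16, 2557--2615

\mn
Liggett, T.M. (1985) {\it Interacting Particle Systems.} Springer, New York

\mn
Liu, D.J., Guo, X., and Evans, J.W. (2007) Quadratic contact process: Phase separation with interface-orientation-dependent equistability. {\it Phys. Rev. Lett.} 98, paper 050601

\mn
Nam, D. (2019) A discontinuous phase transition in the threshold-$\theta\ge2$ contact process on random graphs. arXiv:1907.05005

\mn
Rost, H. (1981) Non-equilibrium behaviour of a many particle process: density profile and local equilibria. {\it Z. Wahrsch. Verw. Gebiete} 58, 41--53

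\mn
Swart, J.M., Szab\'o, R., and Toninelli, C. (2022) Peierls bounds from Toom contours. arXiv:2202.10999

\mn
Swart, J.M., Szab\'o, R., and Toninelli, C. (2025) Peierls bounds from random Toom contours. arXiv:2501.09660

\mn
Toom, A.L. (1980) Stable and attractive trajectories in multicomponent systems. Pages 549--575 in {\it Multicomponent Random Systems.} Dekker, New York

\end{document}
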